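\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[top=3cm,bottom=3cm,left=2.5cm,right=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\md}{\mathrm{mid}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\jap}[1]{\langle#1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
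\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Scattering for the 3D NLS with non-radial random data]{Scattering for the cubic Schr\"odinger equation in 3D with randomized non-radial initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove almost-sure global existence and scattering for the defocusing cubic Schr\"odinger equation on $\R^3$, when the initial data is the unit-scale Wiener randomization of an arbitrary function in $H^s$, $s>1/3$. We assume neither symmetry nor smallness, and the nonlinear part of the solution scatters in the energy space. We also show that this statement is false for every $s<1/3$. Below the scaling-critical regularity $1/2$, the large-data results of Camps and of Shen, Soffer and Wu required a radial function, with $s>3/7$ and $s>17/40$ respectively. In place of the radial Sobolev embedding, we combine a flux estimate along the random waves, a Morawetz estimate whose weight solves a Monge--Amp\`ere equation, and Strichartz estimates on time partitions adapted to each frequency.
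\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the defocusing cubic Schr\"odinger equation
\begin{equation}\label{eq:nls}\tag{NLS}
\begin{cases}
i\partial_tu+\Delta u=|u|^2u,\quad (t,x)\in\R\times\R^3,\\
u(0)=u_0.
\end{cases}
\end{equation}
Smooth solutions conserve the mass $\norm{u}_{L^2}^2$ and the energy
\[
E(u)=\frac12\int_{\R^3}|\nabla u|^2dx+\frac14\int_{\R^3}|u|^4dx .
\]
The scaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$ preserves the equation and the $\dot H^{1/2}$ norm of the data. The problem is locally well-posed in $H^s$ for $s\geq1/2$ (see \cite{Caz}) and ill-posed for $s<1/2$ \cite{CCT}. This paper concerns the long-time behavior of solutions with large random data in the second, \emph{supercritical}, range.

\subsection{Known results}

\subsubsection*{Scattering at subcritical regularity}
Scattering in $H^1$ is due to Ginibre and Velo \cite{GV}. Bourgain \cite{Bou3D} went below the energy space. Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} then reached $s>4/5$ with the I-method and the interaction Morawetz inequality. The whole range $s>1/2$ was obtained by Dodson \cite{Dod19} for radial data, and recently by Su and Zhao \cite{SZ} for general data.

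\subsubsection*{Probabilistic Cauchy theory}
Since the works of Bourgain \cite{Bou96} and of Burq and Tzvetkov \cite{BT}, it is known that supercritical problems can often be solved for almost every choice of random data. On the Euclidean space the standard construction is the following.

\begin{definition}[Wiener randomization]
Fix a smooth function $\psi$ supported in $[-1,1]^3$ with $\sum_{k\in\Z^3}\psi(\cdot-k)=1$, and set $Q_k=\psi(D-k)$. Let $(g_k)_{k\in\Z^3}$ be independent standard complex Gaussian variables. The randomization of $f\in L^2(\R^3)$ is
\[
f^\omega=\sum_{k\in\Z^3}g_k(\omega)Q_kf .
\]
\end{definition}

This operation improves integrability but not Sobolev regularity. B\'enyi, Oh and Pocovnicu \cite{BOP15} proved almost-sure local well-posedness of \eqref{eq:nls} for $f\in H^s$, $s>1/4$, together with scattering for small data and a conditional global result. The exponent in the local theory was lowered in \cite{BOP19,SSW}, and Casteras, F\"oldes and Uraltsev \cite{CFU} treated every $s>0$, locally in time or for small data. Shen, Soffer and Wu \cite{SSW} showed that the nonlinear part of the solution lies in $H^1$ for a short time when $s>1/3$.

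\subsubsection*{Globalization arguments for large data}
Almost-sure scattering for large data was obtained for the energy-critical equation on $\R^4$ by Killip, Murphy and Visan \cite{KMV} and by Dodson, L\"uhrmann and Mendelson \cite{DLM}. For \eqref{eq:nls} it was proved by Camps \cite{Cam} when $s>3/7$, and independently by Shen, Soffer and Wu \cite{SSW} when $s>17/40$. In all these works $f$ is \emph{radial}. The symmetry is used to show that the free evolution of $f^\omega$ gains almost half a derivative in $L^2_tL^\infty_x$. For general $f$ there is no such gain, as a single travelling wave packet shows. Camps \cite{Cam} expected that the radial assumption could be weakened but probably not removed, and suggested $s>1/3$ as a realistic goal. Non-radial results for energy-critical equations were obtained by changing the randomization, either by shrinking the cubes at high frequency \cite{SSW2} or by also randomizing in space or in angle \cite{Bri21,Spi}.

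\subsection{Main result and outline of the proof}
We remove the symmetry assumption and keep the randomization unchanged.

\begin{theorem}\label{thm:main}
Let $s>1/3$ and $f\in H^s(\R^3)$. For almost every $\omega$, equation \eqref{eq:nls} with $u_0=f^\omega$ has a global solution $u\in L^5(\R\times\R^3)$ such that
\[
u-\e^{it\Delta}f^\omega\in C(\R;H^1(\R^3)).
\]
Moreover, there exist $u_\pm\in H^1(\R^3)$ such that
\[
\lim_{t\to\pm\infty}\norm{u(t)-\e^{it\Delta}(f^\omega+u_\pm)}_{H^1(\R^3)}=0 .
\]
\end{theorem}

The solution is unique in $L^\infty_{\rm loc}(\R;L^2\cap L^6)$, a class which contains $\e^{it\Delta}f^\omega+L^\infty_{\rm loc}(\R;H^1)$. It is also the limit in $L^\infty(\R;L^2)$ of the smooth solutions with data $P_{\leq K}f^\omega$, as $K\to\infty$ along dyadic integers. To our knowledge, this is the first large-data scattering theorem for \eqref{eq:nls} that applies to the Wiener randomization of every function in a supercritical Sobolev space.

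The exponent $1/3$ cannot be lowered in this statement, even locally in time.

\begin{theorem}\label{thm:sharp}
Let $s<1/3$. There exists $f\in H^s(\R^3)\cap L^2(\R^3)$ such that, for almost every $\omega$ and every $T>0$, equation \eqref{eq:nls} with $u_0=f^\omega$ has no solution satisfying $u-\e^{it\Delta}f^\omega\in L^\infty([0,T];H^1)$.
\end{theorem}

The obstruction is the self-interaction of one wave packet, which was pointed out in \cite{SSW} at the level of the cubic Picard iterate. We do not treat the endpoint $s=1/3$. Nor do we decide whether scattering persists for $0<s\leq 1/3$ in a class larger than $\e^{it\Delta}f^\omega+H^1$.

\subsubsection{Outline of the proof}
As in \cite{SSW}, we fix a large frequency $N_0$ and write $u=F+v$, where $F=\sum_{N>N_0}F_N$ is the free evolution of the high frequencies of $f^\omega$. We show by a bootstrap argument that the energy of $v$ stays below $\Lambda=N_0^{4/3}$. The main contribution to the energy increment is
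\begin{equation}\label{eq:mainterm}
\sum_{N>N_0}\iint|v|^2v\,\Delta\overline{F_N}\,dxdt .
\end{equation}
A function of energy $\Lambda$ can behave nonlinearly at all frequencies up to $\Lambda$, which is much larger than $N_0$. Thus \eqref{eq:mainterm} cannot be handled by perturbation theory alone. We use three ingredients.

\emph{A flux estimate.} Almost surely, $|F_N|$ is essentially dominated by the square function of its unit-scale pieces. Each piece moves at speed about $N$, and a two-particle Morawetz identity shows that its product with the low frequencies of $v$ gains $N^{-1/2}$ in $L^2_{t,x}$, globally in time. The identity is of the type used in \cite{CKSTT,PV}. Interaction flux estimates between the random and the nonlinear parts of a solution were introduced for the wave equation by Bringmann \cite{Bri20}.

\emph{A Morawetz estimate with a Monge--Amp\`ere weight.} We prove that
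\[
\iint|v|^{14/3}dxdt+\sup_N\iint|v_{\ll N}|^{10/3}|Nv_{\sim N}|^{2/3}dxdt\lesssim\Lambda^{1/2+}.
\]
The first bound is the analogue of Serre's estimate \cite{Ser} on $\iint\rho^{1/3}p$ for a gas of density $\rho$ and pressure $p$, and the use of optimal transport comes from his work. His theorem requires a nonnegative stress tensor, which the Schr\"odinger equation does not have. We choose the weight at each fixed time, and the quantum pressure then has the right sign by a computation close to Kolesnikov's identity for the Fisher information \cite{Kol}. The second bound measures the time that a fast wave can spend in a dense region. To tolerate the forcing term, we represent it as the absorption and emission of free waves.

\emph{Partitions adapted to the frequency.} The $L^{14/3}_{t,x}$ bound divides the time axis into $\Lambda^{5/6+}$ intervals on which $v$ obeys the Strichartz estimates of a free wave, whereas the interaction Morawetz inequality would give $\Lambda^{3/2}$ intervals. For the component of $v$ at a given frequency $N$, fewer intervals suffice, both for $N\ll\Lambda$ and for $N\gg\Lambda$. This step is in the spirit of Dodson's long-time Strichartz estimates \cite{Dod12,Dod19}, and it is needed to reach $s>1/3$.

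\subsubsection{Organization of the paper}
Section~\ref{sec:prelim} contains the function spaces and the only probabilistic step in the proof of Theorem~\ref{thm:main}. Sections~\ref{sec:morawetz} and~\ref{sec:spacetime} give a priori estimates for a forced equation. In Section~\ref{sec:conservation} we bound the forcing term and the energy increment. Both theorems are proved in Section~\ref{sec:final}.

\subsection*{Notations}
Given $s>1/3$, we fix $0<\gamma<1/10$ such that
\[
\alpha\coloneqq\tfrac13+\gamma<s,\qquad\text{and we set}\qquad\sigma\coloneqq\tfrac12+\eps,
\]
where $\eps>0$ is sufficiently small in terms of $\gamma$. The parameter $\Lambda$ is large. Implicit constants may depend on $\gamma,\eps,f,\omega$, but never on $\Lambda$, on frequencies or on time intervals. We write $a\lessapprox b$ if $a\lesssim(\Lambda N)^{C\eps}b$ with an absolute constant $C$, where $N$ is the frequency appearing in the estimate ($N=1$ if there is none). We abbreviate $L^q_tL^r_x$ to $L^qL^r$, and $\norm{\cdot}_r$ is the norm of $L^r_{t,x}$.

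Let $\chi$ be smooth and radial, equal to $1$ for $|\xi|\leq1$ and to $0$ for $|\xi|\geq2$. For $N>0$ we set $P_{\leq N}=\chi(D/N)$ and $P_{>N}=1-P_{\leq N}$. We let $P_1=P_{\leq1}$, and $P_N=P_{\leq N}-P_{\leq N/2}$ for dyadic $N\geq2$. When a frequency $N$ is under consideration, we write
\[
w_\lo=P_{\leq N/32}w,\qquad w_\hi=w-w_\lo,\qquad w_\md=(P_{\leq4N}-P_{\leq N/8})w .
\]
Thus $w_\lo$ has frequencies $|\xi|\leq N/16$, and $w_\md$ has frequencies $N/8\leq|\xi|\leq8N$. We denote by $\kappa_N(x)=cN^3\jap{Nx}^{-10}$ a kernel of integral one. For $\lambda\geq1$ we set
\[
\norm{w}_{[\lambda]}=\norm{w}_{L^2}+\lambda^{-1/2}\norm{w}_{H^\sigma},\qquad\norm{w}_*=\norm{w}_{[\Lambda^\sigma]} .
\]
A function on $J\times\R^3$ is called \emph{smooth} if it belongs to $C^\infty(J;H^m)$ for all $m$.

\section{Preliminaries and probabilistic estimates}\label{sec:prelim}

\subsection{The free evolution and adapted spaces}
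A pair $(q,r)$ is admissible if $q\geq2$ and $2/q+3/r=3/2$. For an interval $J$, let $X(J)=U^2_\Delta(J;L^2)$ and $Y(J)=V^2_\Delta(J;L^2)$ be the usual spaces \cite{HHK,HTT}. We take
\[
\norm{w}_{Y(J)}^2=\sup_{t\in J}\norm{w(t)}_{L^2}^2+\sup_{t_0<\dots<t_n}\sum_j\norm{\e^{-it_{j}\Delta}w(t_{j})-\e^{-it_{j-1}\Delta}w(t_{j-1})}_{L^2}^2,
\]
and we set
\[
\norm{w}_{Y^1}=\norm{w}_Y+\norm{\nabla w}_Y,\qquad\norm{h}_{Y'(J)}=\sup_{\norm{w}_{Y(J)}\leq1}\Big|\int_J\int_{\R^3}h\overline w\,dxdt\Big| .
\]
The following facts are the Strichartz estimates \cite{KT} and Bourgain's bilinear estimate \cite{Bou98}, transferred to these spaces. See \cite{HHK,HTT} and \cite[Section 3]{BOP15}.

\begin{proposition}\label{prop:linear}
\begin{enumerate}[\rm(i)]
\item We have $\norm{w}_Y\lesssim\norm{w}_X$. For admissible $(q,r)$ we have $\norm{w}_{L^qL^r}\lesssim\norm{w}_X$, and $\norm{w}_{L^qL^r}\lesssim\norm{w}_Y$ if $q>2$. In particular $\norm{h}_{Y'}\lesssim\min(\norm{h}_{L^1L^2},\norm{h}_{10/7})$.
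\item If $i\partial_tw+\Delta w=h\in L^1L^2$ on $J=[t_0,t_1]$, then $\norm{w}_{X(J)}\lesssim\norm{w(t_0)}_{L^2}+\norm{h}_{Y'(J)}$.
\item If $1\leq L\lesssim N$, then $\norm{P_Lw\,P_Nz}_2\lesssim LN^{-1/2+\eps}\norm{P_Lw}_Y\norm{P_Nz}_Y$.
\end{enumerate}
\end{proposition}

Summing (iii) over dyadic frequencies, we obtain
\begin{equation}\label{eq:bil}
\norm{wz}_2\lessapprox N^{-1/2}\norm{w}_{Y^1}\norm{z}_Y\quad\text{if $w$ has frequencies $\lesssim N$ and $z$ has frequencies $\gtrsim N$.}
\end{equation}
We also use three direct consequences of the definitions. If $J$ is divided into intervals $J_j$, then
\[
\norm{w}_{Y(J)}^2\lesssim\sum_j\norm{w}_{Y(J_j)}^2,\qquad
\sup_j\norm{h}_{Y'(J_j)}\lesssim\norm{h}_{Y'(J)}\leq\sum_j\norm{h}_{Y'(J_j)} .
\]
If $h\in L^1L^2$, then $T\mapsto\norm{h}_{Y'([0,T])}$ is continuous.

\subsection{Almost-sure estimates for the free evolution}
Let $f\in H^s$. For dyadic $N\geq1$ we set
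\[
F_N=P_N\e^{it\Delta}f^\omega,\qquad\mathcal G_N=\{F_N,\ N^{-1}\partial_1F_N,\ N^{-1}\partial_2F_N,\ N^{-1}\partial_3F_N,\ N^{-2}\Delta F_N\}.
\]

\begin{proposition}\label{prop:random}
For almost every $\omega$ there is $C_\omega$ such that the following hold on $\R\times\R^3$, for all $N$ and all $G\in\mathcal G_N$.
\begin{enumerate}[\rm(a)]
\item If $2\leq q,r\leq\infty$ and $2/q+3/r\leq3/2$, then $\norm{G}_{L^qL^r}\leq C_\omega N^{-\alpha}$.
\item If $N\geq2$, then
\[
|G|^2\leq C_\omega N^{-2\alpha}\Big(\sum_{k\in\Z^3}|\e^{it\Delta}\varphi_k|^2+r_N\Big),
\]
where $\sum_k\norm{\varphi_k}_{L^2}^2\leq1$, $\norm{r_N}_{7/4}\leq N^{-2}$, and $\widehat{\varphi_k}$ is supported in the intersection of $k+[-1,1]^3$ with $\{N/2\leq|\xi|\leq2N\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $G=\sum_kg_kz_k$. The $z_k$ are deterministic free waves with unit-scale Fourier supports, and $\sum_k\norm{z_k(0)}_{L^2}^2\lesssim N^{-2s}$. Let $S^2=\sum_k|z_k|^2$ and $\delta=(s-\alpha)/2$. For $(q,r)$ as in (a), the unit-scale Bernstein inequality and the Strichartz estimate give $\norm{z_k}_{L^qL^r}\lesssim\norm{z_k(0)}_{L^2}$. Hence $\norm{S}_{L^qL^r}\lesssim N^{-s}$.

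At each point, $G(t,x)$ is a complex Gaussian variable of variance $S(t,x)^2$. For finite $q,r$ and $p\geq\max(q,r)$, Minkowski's inequality therefore gives $\mathbb E\norm{G}_{L^qL^r}^p\lesssim N^{-sp}$. Summing over $N$, we find that almost surely $\norm{G}_{L^qL^r}\leq C_\omega N^{-\alpha-\delta}$ for all $N$. The same holds for $\norm{G}_{L^\infty L^2}=\norm{G(0)}_{L^2}$. Since $G$ has space frequencies $\lesssim N$ and time frequencies $\lesssim N^2$, we have
\[
\norm{G}_{L^2L^\infty}\lesssim N^{3/r}\norm{G}_{L^2L^r},\qquad\norm{G}_\infty\lesssim N^{5/r}\norm{G}_r .
\]
Taking $r$ large, we obtain (a) for the four pairs $(\infty,2)$, $(2,6)$, $(2,\infty)$, $(\infty,\infty)$. The other cases follow by interpolation.

For (b), let $\tilde r_N=|G|^2\mathbf 1_{|G|>N^\delta S}$, so that $|G|^2\leq N^{2\delta}S^2+\tilde r_N$. The Gaussian tail bound gives
\[
\mathbb E\norm{\tilde r_N}_{7/4}^{7/4}\lesssim\exp(-N^{2\delta}/2)\norm{S}_{7/2}^{7/2}\lesssim\exp(-N^{2\delta}/2).
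\]
Thus almost surely $\norm{\tilde r_N}_{7/4}\leq C_\omega N^{-3}$ for all $N$. It remains to normalize $z_k(0)$ and $\tilde r_N$.
\end{proof}

\section{Modified Morawetz estimates}\label{sec:morawetz}

In this section and the next one, $J=[0,T]$, and $v,h$ are smooth functions such that
\begin{equation}\label{eq:nlsh}\tag{NLS$_h$}
i\partial_tv+\Delta v=|v|^2v+h\qquad\text{on }J\times\R^3 .
\end{equation}
We assume that
\begin{equation}\label{eq:A1}\tag{A1}
\norm{v}_{L^\infty L^2}\lesssim1,\qquad\norm{\nabla v}_{L^\infty L^2}\leq\Lambda^{1/2},\qquad\int_J\norm{h(t)}_*dt\leq1 .
\end{equation}
By interpolation, $\norm{v(t)}_*\lesssim1$. The following lemma bounds our Morawetz actions.

\begin{lemma}\label{lem:action}
Let $b:\R^3\to\R^3$ be $C^1$ with $|b|\lesssim1$. Assume that $\int|\partial_jb_j|dx_j\lesssim1$ on every unit segment parallel to the $j$-th axis, for $j=1,2,3$. Then
\[
\Big|\int_{\R^3}\overline w\,b\cdot\nabla z\,dx\Big|\lesssim\norm{w}_{H^\sigma}\norm{z}_{H^\sigma} .
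\]
\end{lemma}

\begin{proof}
We treat each $j$ separately and freeze the other two variables, which reduces the claim to dimension one. For $|\ell|\leq1$, the integral of $|b(\cdot+\ell)-b|^2$ over a unit interval is $O(|\ell|)$. Since $\sigma>1/2$, we have $\sum_{m\in\Z}\sup_{[m,m+1]}|w|^2\lesssim\norm{w}_{H^\sigma(\R)}^2$. Therefore
\[
\norm{(bw)(\cdot+\ell)-bw}_{L^2(\R)}\lesssim|\ell|^{1/2}\norm{w}_{H^\sigma(\R)} .
\]
As $1-\sigma<1/2$, this gives $\norm{bw}_{H^{1-\sigma}(\R)}\lesssim\norm{w}_{H^\sigma(\R)}$. We conclude by pairing with $z'\in H^{\sigma-1}(\R)$.
\end{proof}

\subsection{The flux estimate}

\begin{proposition}\label{prop:flux}
Let $N\geq2^{10}$ and $\mu\in\{0,1\}$. Let $y,\tilde h$ be smooth functions such that $i\partial_ty+\Delta y=\mu|y|^2y+\tilde h$ on $J$, and
\[
\sup_{t\in J}\norm{y(t)}_{[N]}+\int_J\norm{\tilde h(t)}_{[N]}dt\lesssim1 .
\]
If $\widehat\varphi$ is supported in $(k+[-1,1]^3)\cap\{N/2\leq|\xi|\leq2N\}$, then
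\[
\norm{y_\lo\,\e^{it\Delta}\varphi}_2^2\lesssim N^{-1}\norm{\varphi}_{L^2}^2 .
\]
\end{proposition}

\begin{proof}
Let $\norm{\varphi}_{L^2}=1$ and $z=\e^{it\Delta}\varphi$. Set $\Psi(x,x')=y(x)z(x')$, $\mathcal D=\nabla_x-\nabla_{x'}$ and $a=\jap{x-x'}$. Define
\[
B(y_1,y_2)=\iint\overline{y_1(x)z(x')}\,\nabla_xa\cdot\mathcal D\big(y_2(x)z(x')\big)dxdx' .
\]
By Lemma~\ref{lem:action}, $|B(y_1,y_2)|\lesssim N\norm{y_1}_{[N]}\norm{y_2}_{[N]}$. The function $\Psi$ solves a Schr\"odinger equation on $\R^6$ with potential $\mu|y(x)|^2$ and source $\tilde h(x)z(x')$. The virial identity reads
\begin{multline*}
\frac d{dt}2\im B(y,y)=\iint\Big(4D_x^2a(\mathcal D\Psi,\overline{\mathcal D\Psi})-4(\Delta_x^2a)|\Psi|^2+\mu(\Delta_xa)|y(x)|^4|z(x')|^2\Big)dxdx'\\
+2\im\big(B(-i\tilde h,y)+B(y,-i\tilde h)\big).
\end{multline*}
We have $D_x^2a\geq\jap{x-x'}^{-3}\Id$ and $-\Delta_x^2a=15\jap{x-x'}^{-7}\geq0$. Integrating in time, we get
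\begin{equation}\label{eq:flux1}
\int_J\iint\jap{x-x'}^{-3}|\mathcal D\Psi|^2dxdx'dt\lesssim N .
\end{equation}
Let $\chi_1$ be smooth, equal to $1$ on $[-1,1]^3$ and supported in $[-2,2]^3$. The function $y_\lo(x)z(x')$ is obtained by applying to $\mathcal D\Psi$ the vector-valued multiplier
\[
\chi(32\xi/N)\,\chi_1(\eta-k)\,\frac{\xi-\eta}{i|\xi-\eta|^2} .
\]
On its support $|\xi-\eta|\sim N$, so its kernel is $O(N^{-1}\kappa_N(x)\kappa_1(x'))$. We restrict to $x=x'$ and use the Cauchy--Schwarz inequality:
\[
\int|y_\lo z|^2dx\lesssim N^{-2}\iint(\kappa_N*\kappa_1)(x-x')|\mathcal D\Psi|^2dxdx' .
\]
Since $\kappa_N*\kappa_1\lesssim\jap{\cdot}^{-3}$, the result follows from \eqref{eq:flux1}.
\end{proof}

\subsection{A Morawetz estimate with a Monge--Amp\`ere weight}
Let $\T_R=(\R/R\Z)^3$. We use the following classical theorem (see \cite{Li} and the introduction of \cite{CL}). For each smooth positive function $\varrho$ on $\T_R$ with mean $1$, there is a unique smooth function $\Phi$ on $\T_R$ with mean $0$ such that
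\[
\Id+D^2\Phi>0,\qquad\det(\Id+D^2\Phi)=\varrho .
\]
The cofactor matrix of $\Id+D^2\Phi$ is divergence-free. Hence the linearized operator is elliptic, in divergence form, and invertible on H\"older spaces of functions with mean zero. By the implicit function theorem, $\Phi$ is $C^1$ with respect to a parameter whenever $\varrho$ is.

\begin{proposition}\label{prop:MA}
Under \eqref{eq:A1}, we have for all $N\geq1$
\begin{align}
\int_J\int_{\R^3}|v|^{14/3}dxdt&\lesssim\Lambda^\sigma,\label{eq:MA1}\\
\int_J\int_{\R^3}|v_\lo|^{10/3}|Nv_\md|^{2/3}dxdt&\lesssim\Lambda^\sigma .\label{eq:MA2}
\end{align}
\end{proposition}

\begin{proof}
\textbf{Step 1: conservation laws without source.} For $\tau\in J$, set
\[
\beta(\tau)^2=\norm{h(\tau)}_*+T^{-1},\qquad w^\pm_\tau=\frac1{\sqrt2}\big(\beta(\tau)v(\tau)\mp i\beta(\tau)^{-1}h(\tau)\big).
\]
For every sesquilinear expression $B$,
\begin{equation}\label{eq:polar}
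B(w^+_\tau,w^+_\tau)-B(w^-_\tau,w^-_\tau)=B(v,-ih)(\tau)+B(-ih,v)(\tau).
\end{equation}
For $t\in J$, we define a positive measure $\nu_t$ on the set of functions on $\R^3$ by
\[
\int q(w)\,d\nu_t(w)=q(v(t))+\int_t^Tq\big(\e^{i(t-\tau)\Delta}w^+_\tau\big)d\tau+\int_0^tq\big(\e^{i(t-\tau)\Delta}w^-_\tau\big)d\tau .
\]
Since $\norm{w^\pm_\tau}_*\lesssim\beta(\tau)$ and $\int_J\beta^2\leq2$,
\begin{equation}\label{eq:nu}
\int\norm{w}_*^2\,d\nu_t(w)\lesssim1 .
\end{equation}
Let $q(w)=B(w,w)$. When we differentiate $\int q\,d\nu_t$ in $t$, the endpoints of the two integrals produce $q(w^-_t)-q(w^+_t)$. By \eqref{eq:polar}, this cancels the contribution of $h$ to $\partial_tq(v)$.

Fix $R\geq1$. For a quadratic density $q(w)$, such as $|w|^2$, we smooth and periodize:
\[
[q(w)](t,x)=\sum_{m\in\Z^3}\int\big(\kappa_N*q(w)\big)(x+Rm)\,d\nu_t(w).
\]
Define on $J\times\T_R$
\begin{gather*}
\rho=R^{-3}+[|w|^2],\qquad p=2\im[\overline w\nabla w],\qquad S_{jk}=4\re[\partial_j\overline w\,\partial_kw],\\
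\Pi(t,x)=\sum_{m\in\Z^3}(\kappa_N*|v|^4)(t,x+Rm).
\end{gather*}
These functions are $C^1$ in $t$ and smooth in $x$, because the densities lie in $W^{n,1}(\R^3)$ for every $n$. The local conservation laws of mass and momentum, with the cancellation above, give
\begin{equation}\label{eq:fluid}
\partial_t\rho+\dv p=0,\qquad\partial_tp+\dv S-\nabla\Delta\rho+\nabla\Pi=0 .
\end{equation}
The total mass $M=\int_{\T_R}\rho$ is constant, and $1\leq M\lesssim1$ by \eqref{eq:nu}.

\textbf{Step 2: the weight.} Let $\Phi(t)$ be the periodic function with mean zero such that
\begin{equation}\label{eq:MAeq}
A\coloneqq\Id+D^2\Phi>0,\qquad\det A=R^3M^{-1}\rho ,
\end{equation}
and consider the action
\[
\mathcal M(t)=\int_{\T_R}p\cdot\nabla\Phi\,dx .
\]
The function $\partial_j^2\Phi$ is at least $-1$ and has mean zero on each period in $x_j$. Thus $\int_0^R|\partial_j^2\Phi|dx_j\leq2R$, and consequently $|\partial_j\Phi|\leq2R$. So every translate of $R^{-1}\nabla\Phi$ satisfies the hypotheses of Lemma~\ref{lem:action}. Unfolding the periodization and using \eqref{eq:nu}, we obtain
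\begin{equation}\label{eq:Mbound}
|\mathcal M(t)|\lesssim R\int\norm{w}_{H^\sigma}^2d\nu_t(w)\lesssim R\Lambda^\sigma .
\end{equation}

\textbf{Step 3: monotonicity.} Set $\Theta=S-\rho^{-1}(p\otimes p+\nabla\rho\otimes\nabla\rho)$. Then
\[
S-D^2\rho=\Theta+\rho^{-1}p\otimes p-\rho D^2\log\rho .
\]
By \eqref{eq:fluid} and $D^2\Phi=A-\Id$,
\begin{equation}\label{eq:dM}
\begin{split}
\mathcal M'&=\int(S-D^2\rho+\Pi\,\Id):D^2\Phi+\int p\cdot\nabla\partial_t\Phi\\
&=\int A:(\Theta+\Pi\,\Id)+T_1+T_2-\int(\tr S+3\Pi),
\end{split}
\end{equation}
where the integrals are over $\T_R$ and
\[
T_1=\int\rho^{-1}Ap\cdot p+\int p\cdot\nabla\partial_t\Phi,\qquad T_2=-\int\rho A:D^2\log\rho .
\]
We claim that $T_1\geq0$ and $T_2\geq0$. By \eqref{eq:MAeq}, $\rho A^{-1}$ is a constant multiple of the cofactor matrix of $A$, so it is divergence-free. Differentiating \eqref{eq:MAeq} in time gives $\dv(\rho A^{-1}\nabla\partial_t\Phi)=-\dv p$. Hence $\int p\cdot\nabla\partial_t\Phi=-\int\rho|A^{-1/2}\nabla\partial_t\Phi|^2$, and
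\[
T_1=\int\rho^{-1}\big|A^{1/2}p+\rho A^{-1/2}\nabla\partial_t\Phi\big|^2\geq0 .
\]
Next, write $A^{-1}=(A^{kl})$, sum over repeated indices, and set $B_i=A^{-1/2}(\partial_iA)A^{-1/2}$. Differentiating the logarithm of \eqref{eq:MAeq} twice in space, and using $\partial_i\partial_jA_{kl}=\partial_k\partial_lA_{ij}$, we find
\[
\partial_i\partial_j\log\rho=A^{kl}\partial_k\partial_lA_{ij}-\tr(B_iB_j).
\]
One integration by parts yields
\[
T_2=\int\rho A^{kl}\partial_kA_{ij}\partial_lA_{ij}+\int\rho A_{ij}\tr(B_iB_j).
\]
Both terms are nonnegative, since $A>0$ and $(\tr(B_iB_j))_{ij}$ is a Gram matrix. This proves the claim.

\textbf{Step 4: coercivity.} For $\theta\in\R^3$ we have $\partial_\theta\rho+ip\cdot\theta=2[\overline w\partial_\theta w]$. Hence
\[
\rho\,\Theta\theta\cdot\theta\geq4\Big([|w|^2]\,[|\partial_\theta w|^2]-\big|[\overline w\partial_\theta w]\big|^2\Big).
\]
The bracket is an integral against a positive measure. By Lagrange's identity, the right-hand side is twice the double integral of $|w\,\partial_\theta w'-w'\partial_\theta w|^2$ against this measure. In particular $\Theta\geq0$. Keeping only the terms with $w=w'=v$ and $m=m'=0$, we get for all $x\in\R^3$
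\[
\rho\tr\Theta(x)\geq2\iint\kappa_N(x-y)\kappa_N(x-y')|W(y,y')|^2dydy',
\]
where $W(y,y')=v(y)\nabla v(y')-v(y')\nabla v(y)$. Now $\widehat W(\xi,\eta)=i(\eta-\xi)\widehat v(\xi)\widehat v(\eta)$. Therefore $v_\lo(y)\,Nv_\md(y')$ is obtained by applying to $W$ the multiplier
\[
\chi(32\xi/N)\big(\chi(\eta/4N)-\chi(8\eta/N)\big)\frac{N(\eta-\xi)}{i|\eta-\xi|^2} .
\]
On its support $|\eta-\xi|\geq N/16$, so this is a fixed smooth compactly supported function of $(\xi,\eta)/N$. Its kernel is $O(\kappa_N(y)\kappa_N(y'))$. We also have $|v_\lo|\lesssim\kappa_N*|v|$. Jensen's inequality now gives, pointwise on $\R^3$,
\begin{equation}\label{eq:lower}
\rho\tr\Theta\gtrsim|v_\lo|^2|Nv_\md|^2,\qquad\rho\gtrsim|v_\lo|^2,\qquad\Pi\gtrsim|v_\lo|^4 .
\end{equation}
Since $\Theta\geq0$, we have $\det(\Theta+\Pi\,\Id)\geq\Pi^3+\Pi^2\tr\Theta$. By the arithmetic--geometric mean inequality, \eqref{eq:MAeq} and \eqref{eq:lower},
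\begin{align*}
A:(\Theta+\Pi\,\Id)&\geq3\big(\det A\,\det(\Theta+\Pi\,\Id)\big)^{1/3}\geq3RM^{-1/3}\big(\rho\Pi^3+\Pi^2\rho\tr\Theta\big)^{1/3}\\
&\gtrsim R\big(|v_\lo|^{14/3}+|v_\lo|^{10/3}|Nv_\md|^{2/3}\big).
\end{align*}
We integrate \eqref{eq:dM} over $J$, use \eqref{eq:Mbound}, and divide by $R$:
\[
\int_J\int_{[-R/2,R/2]^3}\big(|v_\lo|^{14/3}+|v_\lo|^{10/3}|Nv_\md|^{2/3}\big)dxdt\lesssim\Lambda^\sigma+\frac1R\int_J\int_{\T_R}(\tr S+3\Pi)\,dxdt .
\]
The last integral is finite and does not depend on $R$. Letting $R\to\infty$ proves \eqref{eq:MA2}, as well as \eqref{eq:MA1} with $v_\lo$ in place of $v$. Finally we let $N\to\infty$ in the latter bound and use Fatou's lemma.
\end{proof}

\section{Spacetime bounds for the forced NLS equation}\label{sec:spacetime}

In addition to \eqref{eq:A1}, we now assume that
\begin{equation}\label{eq:A2}\tag{A2}
h=h'+h'',\qquad\norm{\nabla h'}_{L^1L^2(J)}\leq\Lambda,\qquad\norm{\nabla h''}_{Y'(J)}\leq1 .
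\end{equation}
Then $J$ can be divided into $O(\Lambda^{1/2})$ intervals on each of which $\norm{\nabla h}_{Y'}\lesssim\Lambda^{1/2}$. Let $0<\delta\leq1$. By \eqref{eq:MA1}, we can refine this partition into $O(\Lambda^\sigma/\delta)$ intervals $I$ such that
\begin{equation}\label{eq:delta}
\int_I\int_{\R^3}|v|^{14/3}dxdt\leq\delta,\qquad\norm{\nabla h}_{Y'(I)}\lesssim\Lambda^{1/2}.
\end{equation}

\subsection{Local estimates}

\begin{lemma}\label{lem:local}
Let $I\subset J$ satisfy \eqref{eq:delta}.
\begin{enumerate}[\rm(a)]
\item We have $\norm{v}_{X(I)}\lesssim1$, and $\norm{P_{>N}v}_{X(I)}\lesssim\Lambda^{1/2}N^{-1}+\delta^{3/2}$ for all $N>0$.
\item If $\delta=c\Lambda^{-1/3}$ with a small constant $c>0$, then $\norm{\nabla v}_{X(I)}\lesssim\Lambda^{1/2}$ and $\norm{v}_{L^5(I\times\R^3)}\lesssim1$.
\end{enumerate}
\end{lemma}

\begin{proof}
All norms are taken on $I$.

(a) By H\"older's inequality,
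\begin{equation}\label{eq:holder}
\norm{w_1w_2w_3}_{10/7}\leq\norm{w_1}_{14/3}\norm{w_2}_{14/3}\norm{w_3}_{14/3}^{1/3}\norm{w_3}_{10/3}^{2/3} .
\end{equation}
Proposition~\ref{prop:linear} and \eqref{eq:A1} then give $\norm{v}_X\lesssim1+\delta^{1/2}\norm{v}_X^{2/3}$. Since $v$ is smooth, this norm is finite, and the first claim follows.

Let $Z(N)=\norm{P_{>N}v}_X$. The projection $P_{>N}$ annihilates $|P_{\leq N/8}v|^2P_{\leq N/8}v$, so in $P_{>N}(|v|^2v)$ one factor can be taken to be $P_{>N/8}v$. The initial data and the forcing term contribute $O(\Lambda^{1/2}N^{-1})$. By \eqref{eq:holder},
\[
Z(N)\lesssim\Lambda^{1/2}N^{-1}+\delta^{1/2}Z(N/8)^{2/3} .
\]
The quantity $Q=\sup_{N>0}Z(N)/(\Lambda^{1/2}N^{-1}+\delta^{3/2})$ is finite. Since $\delta^{1/2}=(\delta^{3/2})^{1/3}$, the last inequality implies $Q\lesssim1+Q^{2/3}$. Hence $Q\lesssim1$.

(b) Let $Z=\norm{\nabla v}_{10/3}+\norm{\nabla v}_{L^{10}L^{30/13}}$. By interpolation and Sobolev embedding,
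\[
\norm{v}_5^2\leq\norm{v}_{14/3}^{7/4}\norm{v}_{10}^{1/4}\lesssim\delta^{3/8}Z^{1/4} .
\]
Therefore
\[
Z\lesssim\norm{\nabla v}_X\lesssim\Lambda^{1/2}+\norm{v}_5^2\norm{\nabla v}_{10/3}\lesssim\Lambda^{1/2}+c^{3/8}\Lambda^{-1/8}Z^{5/4} .
\]
The same holds on each subinterval of $I$. A continuity argument gives $Z\lesssim\Lambda^{1/2}$, and both claims follow.
\end{proof}

\subsection{Global estimates}

\begin{proposition}\label{prop:global}
Assume \eqref{eq:A1} and \eqref{eq:A2}. On $J\times\R^3$,
\begin{equation}\label{eq:G1}
\norm{v}_5^5\lessapprox\Lambda^{5/6},\qquad\norm{v}_{Y^1}+\norm{\nabla v}_{L^2L^6}\lessapprox\Lambda^{11/12},\qquad\norm{v}_{L^2L^\infty}\lessapprox\Lambda^{1/2}.
\end{equation}
For $N\geq\Lambda^{3/4}$,
\begin{gather}
\norm{v_\hi}_{L^2L^6}\lessapprox\Lambda^{7/12}N^{-2/3},\qquad\norm{v_\hi}_{L^4L^3}\lessapprox\Lambda^{13/24}N^{-5/6},\label{eq:G2}\\
\norm{v_\lo\,Nv_\md}_2\lessapprox\Lambda^{17/12}N^{-1/2}.\label{eq:G3}
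\end{gather}
For $\Lambda^{3/4}\leq N\leq\Lambda^{5/4}$,
\begin{equation}\label{eq:G4}
\norm{Nv_\md}_{10/3}^{10/3}\lessapprox\Lambda^{5/2}\min(1,\Lambda/N).
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Coarse partitions.} Let $L\geq\Lambda^{1/2}$ and take $\delta=\Lambda^{1/3}L^{-2/3}$. There are $O(\Lambda^{1/6+\eps}L^{2/3})$ intervals, and on each of them $\norm{P_{>L}v}_X\lesssim\Lambda^{1/2}L^{-1}$ by Lemma~\ref{lem:local}(a). For admissible $(q,r)$ we deduce
\begin{equation}\label{eq:LTS}
\norm{P_{>L}v}_{L^qL^r}\lesssim(\Lambda^{1/6+\eps}L^{2/3})^{1/q}\Lambda^{1/2}L^{-1}.
\end{equation}
The choice $L=N/32$ gives \eqref{eq:G2}. Taking $\delta=1$ instead, we obtain $\norm{v}_{L^2L^6}\lessapprox\Lambda^{1/4}$. By Bernstein's inequality and \eqref{eq:LTS},
\[
\norm{v}_{L^2L^\infty}\lessapprox\Lambda^{1/4}\Lambda^{1/4}+\sum_{L=2^j\Lambda^{1/2},\ j\geq0}L^{1/2}\Lambda^{7/12}L^{-2/3}\lesssim\Lambda^{1/2}.
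\]

\textbf{The fine partition.} Take $\delta=c\Lambda^{-1/3}$. We obtain $n\lessapprox\Lambda^{5/6}$ intervals $I_j$ on which
\[
\norm{v}_X+\norm{\nabla v}_X\lesssim\Lambda^{1/2},\qquad\norm{v}_5\lesssim1 .
\]
By \eqref{eq:bil}, we also have $\norm{v_\lo\,Nv_\md}_2\lessapprox\Lambda N^{-1/2}$ on each $I_j$. Summing over $j$ proves the first two bounds in \eqref{eq:G1}, the bound \eqref{eq:G3}, and \eqref{eq:G4} for $N\leq\Lambda$.

\textbf{Grouping the intervals.} It remains to prove \eqref{eq:G4} for $\Lambda\leq N\leq\Lambda^{5/4}$. Write $v=v_1+v_2$ with $v_1=P_{\leq N/64}v$, so that $(|v_1|^2v_1)_\md=0$. On $I_j$ we have $\norm{v_2}_Y\lesssim\Lambda^{1/2}N^{-1}$ and
\[
\norm{v_2}_5\lesssim\norm{|\nabla|^{1/2}v_2}_{L^5L^{30/11}}\lesssim\Lambda^{1/2}N^{-1/2}.
\]
If $\norm{w}_{Y(I_j)}\leq1$, then \eqref{eq:bil} gives
\[
\Big|\int_{I_j}\int(|v|^2v)_\md\,\overline w\,dxdt\Big|\lesssim\norm{v_1w_\md}_2\norm{v_1v_2}_2+\norm{w_\md}_{10/3}\norm{v_2}_{10/3}\norm{v_2}_5^2\lessapprox\Lambda^{3/2}N^{-2}.
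\]
On a union of at most $N/\Lambda$ consecutive intervals $I_j$, we therefore have $\norm{N(|v|^2v)_\md}_{Y'}\lessapprox\Lambda^{1/2}$. We cover $J$ by $\lessapprox\Lambda^{11/6}N^{-1}$ such unions. We then insert $O(\Lambda^{1/2})$ more division points to ensure that $\norm{\nabla h}_{Y'}\lesssim\Lambda^{1/2}$ on each piece. This does not change the order of the number of pieces, since $\Lambda^{1/2}\leq\Lambda^{11/6}N^{-1}$. On each piece, Proposition~\ref{prop:linear}(ii) gives $\norm{Nv_\md}_X\lessapprox\Lambda^{1/2}$. Hence $\norm{Nv_\md}_{10/3}^{10/3}\lessapprox\Lambda^{11/6}N^{-1}\Lambda^{5/3}$, which is \eqref{eq:G4}.
\end{proof}

\section{Almost conservation of the energy}\label{sec:conservation}

\subsection{Setting up the argument}
Fix $\omega$ as in Proposition~\ref{prop:random}. Let $N_0<K$ be large dyadic integers, and set $\Lambda=N_0^{4/3}$. Let $u$ be the solution of \eqref{eq:nls} with data $P_{\leq K}f^\omega$. It is global and smooth, by the $H^1$ theory and persistence of regularity \cite{Caz}. All the estimates below are uniform in $K$. We write
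\[
F=\sum_{N_0<N\leq K}F_N,\qquad v=u-F,\qquad v(0)=P_{\leq N_0}f^\omega .
\]
Conservation of mass gives $\norm{v}_{L^\infty L^2}\lesssim1$. The function $v$ solves \eqref{eq:nlsh} with $h=h_1+h_2$, where
\[
h_1=2|v|^2F+v^2\overline F,\qquad h_2=2|F|^2v+F^2\overline v+|F|^2F .
\]
In the part of $h_1$ containing $F_N$, we split $v=v_\lo+v_\hi$ at the frequency $N$, and we define
\begin{equation}\label{eq:split}
h''=h_2+\sum_{\Lambda^3<N\leq K}\big(2|v_\lo|^2F_N+v_\lo^2\overline{F_N}\big),\qquad h'=h-h'' .
\end{equation}
\emph{Throughout this section we assume that \eqref{eq:A1} and \eqref{eq:A2} hold on $J=[0,T]$ for this decomposition.} All frequencies of $F$ satisfy $N\geq\Lambda^{3/4}$. Since $\eps\ll\gamma$, the following summation rule holds:
\begin{equation}\label{eq:sum}
a_N\lessapprox N^{-\gamma}\ \text{ for all }N>N_0\quad\Longrightarrow\quad\sum_{N>N_0}a_N\lesssim\Lambda^{-\gamma/2}.
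\end{equation}

\begin{lemma}\label{lem:products}
Let $N>N_0$, $G\in\mathcal G_N$ and $L\leq N/64$. Then
\begin{gather}
\norm{Gv_\lo}_2+\norm{GF_L}_2\lesssim N^{-1/2-\alpha},\label{eq:P1}\\
\norm{Gv_\lo}_{L^2L^3}+\norm{Gv_\hi}_{L^2L^3}\lessapprox\Lambda^{1/6}N^{-2/3-\gamma}.\label{eq:P2}
\end{gather}
\end{lemma}

\begin{proof}
Since $N\geq\Lambda^\sigma$, we have $\norm{\cdot}_{[N]}\leq\norm{\cdot}_*$, and Proposition~\ref{prop:flux} applies to $y=v$. It also applies to the free wave $y=F_L$, which satisfies $y_\lo=y$. In both cases $\norm{y_\lo}_{14/3}^2\lesssim N$, by \eqref{eq:MA1} or Proposition~\ref{prop:random}(a). By Proposition~\ref{prop:random}(b),
\[
\norm{Gy_\lo}_2^2\lesssim N^{-2\alpha}\Big(N^{-1}\sum_k\norm{\varphi_k}_{L^2}^2+\norm{r_N}_{7/4}\norm{y_\lo}_{14/3}^2\Big)\lesssim N^{-1-2\alpha}.
\]
This is \eqref{eq:P1}. Next, by \eqref{eq:G1} and \eqref{eq:G2},
\begin{align*}
\norm{Gv_\lo}_{L^2L^3}&\lesssim\norm{Gv_\lo}_2^{2/3}\big(\norm{G}_\infty\norm{v}_{L^2L^\infty}\big)^{1/3}\lessapprox\Lambda^{1/6}N^{-1/3-\alpha},\\
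\norm{Gv_\hi}_{L^2L^3}&\leq\norm{G}_{L^4L^\infty}\norm{v_\hi}_{L^4L^3}\lessapprox\Lambda^{13/24}N^{-5/6-\alpha}.
\end{align*}
The second bound is at most the first, because $N\geq\Lambda^{3/4}$.
\end{proof}

\subsection{Estimates on the forcing term}

\begin{proposition}\label{prop:forcing}
We have
\[
\int_J\norm{h(t)}_*dt+\Lambda^{-1}\norm{\nabla h'}_{L^1L^2}+\norm{\nabla h''}_{Y'}+\norm{\nabla h_2}_{Y'}\lesssim\Lambda^{-\gamma/2}.
\]
\end{proposition}

\begin{proof}
We omit complex conjugates, which play no role. By \eqref{eq:sum}, it suffices to show that the terms in which the highest frequency of $F$ is $N$ contribute $\lessapprox N^{-\gamma}$ to the left-hand side.

\medskip\noindent\textbf{At least two random factors.} These terms make up $h_2$. For a given $N$ there are $O(\log^2N)$ of them, of the form $H=F_NF_Lz$, where $N_0<L\leq N$ and $z$ is $v_\hi$, $v_\lo$, or $F_{L'}$ with $L'\leq L$. We show that
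\[
\norm{H}_{L^1H^\sigma}+\norm{\nabla H}_{Y'}\lessapprox N^{-\gamma}.
\]
Both norms are controlled by $\norm{H}_{L^1H^1}$.

\emph{Case 1: $z=v_\hi$.} We put both random factors in $L^2L^\infty$ and use $\norm{v_\hi}_{L^\infty L^2}\lesssim\Lambda^{1/2}N^{-1}$. The Leibniz rule gives
\[
\norm{H}_{L^1H^1}\lesssim N^{-\alpha}L^{-\alpha}\Lambda^{1/2}\leq N^{-\gamma}N_0^{-2/3}\Lambda^{1/2}=N^{-\gamma}.
\]

\emph{Case 2: $z=F_{L'}$ with $L'>N/64$.} We put the three factors in $L^3L^6$ and obtain $\norm{H}_{L^1H^1}\lesssim N^{1-3\alpha}=N^{-3\gamma}$.

\emph{Case 3: $z=v_\lo$, or $z=F_{L'}$ with $L'\leq N/64$.} Here $H$ has frequencies $\lesssim N$. By \eqref{eq:P1},
\[
\norm{H}_{L^1L^2}\leq\norm{F_Nz}_2\norm{F_L}_{L^2L^\infty}\lesssim N^{-1/2-\alpha}L^{-\alpha}.
\]
This suffices for the $L^1H^\sigma$ norm. If $L\geq N^{1/2}$, it also gives $\norm{H}_{L^1H^1}\lesssim N^{1/2-3\alpha/2}=N^{-3\gamma/2}$. If $L<N^{1/2}$, then $H$ has frequencies $\sim N$. Testing against $w$ with frequencies $\sim N$ and $\norm{w}_Y\lesssim1$, and using \eqref{eq:bil}, we get
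\[
\norm{\nabla H}_{Y'}\lesssim N\norm{F_Nz}_2\sup_w\norm{F_Lw}_2\lessapprox N^{-\alpha}L^{1-\alpha}\leq N^{-3\gamma/2}.
\]

\medskip\noindent\textbf{One random factor and two low-frequency factors.} The product $H=F_Nv_\lo v_\lo$ has frequencies $\sim N$. By \eqref{eq:P1} and \eqref{eq:G1},
\[
\norm{H}_{L^1L^2}\lesssim\norm{F_Nv_\lo}_2\norm{v}_{L^2L^\infty}\lessapprox\Lambda^{1/2}N^{-5/6-\gamma}.
\]
At these frequencies $\norm{\cdot}_*\lessapprox\Lambda^{-1/4}N^{1/2}\norm{\cdot}_{L^2}$. Hence
\[
\int_J\norm{H}_*dt\lessapprox\Lambda^{1/4}N^{-1/3-\gamma}\leq N^{-\gamma}.
\]
If $N\leq\Lambda^3$, the term belongs to $h'$, and $\norm{\nabla H}_{L^1L^2}\lessapprox\Lambda^{1/2}N^{1/6-\gamma}\leq\Lambda N^{-\gamma}$. If $N>\Lambda^3$, it belongs to $h''$. By duality, \eqref{eq:bil} and \eqref{eq:G1},
\[
\norm{\nabla H}_{Y'}\lessapprox N\norm{F_Nv_\lo}_2\,N^{-1/2}\norm{v}_{Y^1}\lessapprox\Lambda^{11/12}N^{-1/3-\gamma}\leq N^{-\gamma}.
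\]

\medskip\noindent\textbf{One random factor and a high-frequency factor.} The remaining terms are $H=F_Nv_\hi z$ with $z\in\{v_\lo,v_\hi\}$. They belong to $h'$. By \eqref{eq:P2} and \eqref{eq:G2},
\[
\norm{H}_{L^1L^2}\leq\norm{F_Nz}_{L^2L^3}\norm{v_\hi}_{L^2L^6}\lessapprox\Lambda^{3/4}N^{-4/3-\gamma}\leq\Lambda^{-1/4}N^{-\gamma}.
\]
For the gradient we use the Leibniz rule, \eqref{eq:P2}, \eqref{eq:G1}, and the bound $N\norm{v_\hi}_{L^2L^6}\lesssim\norm{\nabla v}_{L^2L^6}$:
\[
\norm{\nabla H}_{L^1L^2}\lessapprox\Lambda^{1/6}N^{-2/3-\gamma}\norm{\nabla v}_{L^2L^6}\lessapprox\Lambda^{13/12}N^{-2/3-\gamma}\leq\Lambda^{7/12}N^{-\gamma}.
\]
Interpolating, $\norm{H}_{L^1H^\sigma}\lessapprox\Lambda^{1/6}N^{-\gamma}$. Hence $\int_J\norm{H}_*dt\lessapprox N^{-\gamma}$, and the proof is complete.
\end{proof}

\subsection{Modified energy increment}
Write $(w,z)=\re\int_{\R^3}w\overline z\,dx$. Following the integration by parts in time of Oh and Pocovnicu \cite{OP}, we include in the energy the term that is linear in $F$:
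\[
\mathcal E(t)=E(v(t))+(|v|^2v,F)(t).
\]

\begin{proposition}\label{prop:energy}
We have $\norm{\nabla v}_{L^\infty L^2(J)}^2\lesssim\Lambda^{1-\gamma/2}$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:random}(a) and Young's inequality,
\[
\mathcal E(t)\geq\tfrac12\norm{\nabla v(t)}_{L^2}^2-C,\qquad\mathcal E(0)\lesssim N_0^{2-2\alpha}=\Lambda^{1-3\gamma/2}.
\]
It therefore suffices to bound the increment of $\mathcal E$. We have $\frac d{dt}E(v)=-(h,\partial_tv)$ and
\[
\frac d{dt}(|v|^2v,F)=(h_1,\partial_tv)+(|v|^2v,i\Delta F).
\]
Since $\partial_tv=i\Delta v-i|u|^2u$, it follows that
\begin{equation}\label{eq:dE}
\frac{d\mathcal E}{dt}=(|v|^2v,i\Delta F)+(\nabla h_2,i\nabla v)+(h_2,i|u|^2u).
\end{equation}
We integrate over a subinterval $[0,t]$ of $J$. By Proposition~\ref{prop:forcing} and \eqref{eq:G1}, the second term contributes at most $C\norm{\nabla h_2}_{Y'}\norm{v}_{Y^1}\lessapprox\Lambda^{11/12}$. By \eqref{eq:MA1}, the third term contributes at most
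\[
C\iint\big(|F|^2|v|^4+|F|^6\big)dxdt\lesssim\norm{F}_{14}^2\norm{v}_{14/3}^4+\norm{F}_6^6\lesssim\Lambda^{6\sigma/7}.
\]
Both bounds are acceptable, since $\gamma<1/10$.

We turn to the first term of \eqref{eq:dE}. Fix $N>N_0$, let $G=N^{-2}\Delta F_N$, and expand $v=v_\lo+v_\hi$ in $(|v|^2v,i\Delta F_N)$. The term with three factors $v_\lo$ vanishes. In the terms with exactly one factor $v_\hi$, only the frequencies $N/4\leq|\xi|\leq4N$ of this factor contribute, so it can be replaced by $v_\md$. The contribution of $F_N$ is thus $O(\mathrm I_N+\mathrm{II}_N)$, where
\[
\mathrm I_N=N\iint|G||v_\lo|^2|Nv_\md|\,dxdt,\qquad\mathrm{II}_N=N^2\iint|G|\big(|v_\lo|+|v_\hi|\big)|v_\hi|^2dxdt .
\]
By \eqref{eq:sum}, it is enough to prove that $\mathrm I_N+\mathrm{II}_N\lessapprox\Lambda N^{-\gamma}$.

\medskip\noindent\textbf{Term $\mathrm{II}_N$.} By \eqref{eq:P2} and \eqref{eq:G2},
\[
\mathrm{II}_N\lessapprox N^2\cdot\Lambda^{1/6}N^{-2/3-\gamma}\cdot\norm{v_\hi}_{L^4L^3}^2\lessapprox\Lambda^{5/4}N^{-1/3-\gamma}\leq\Lambda N^{-\gamma}.
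\]

\medskip\noindent\textbf{Term $\mathrm I_N$ for $N\geq\Lambda^{5/4}$.} By \eqref{eq:P1} and \eqref{eq:G3},
\[
\mathrm I_N\leq N\norm{Gv_\lo}_2\norm{v_\lo\,Nv_\md}_2\lessapprox\Lambda^{17/12}N^{-1/3-\gamma}\leq\Lambda N^{-\gamma}.
\]

\medskip\noindent\textbf{Term $\mathrm I_N$ for $N\leq\Lambda^{5/4}$.} We factor the integrand as
\[
|G|^{\frac2{13}}\,\big(|G|^2|v_\lo|^2\big)^{\frac{11}{26}}\,\big(|v_\lo|^{10/3}|Nv_\md|^{2/3}\big)^{\frac9{26}}\,\big(|Nv_\md|^{10/3}\big)^{\frac6{26}}.
\]
We apply H\"older's inequality with $\frac{11}{26}+\frac9{26}+\frac6{26}=1$. The four factors are estimated by Proposition~\ref{prop:random}(a), \eqref{eq:P1}, \eqref{eq:MA2} and \eqref{eq:G4}, in this order:
\begin{align*}
\mathrm I_N&\lessapprox N\cdot N^{-\frac{2\alpha}{13}}\cdot N^{-\frac{11}{26}(1+2\alpha)}\cdot\Lambda^{\frac9{52}}\cdot\big(\Lambda^{5/2}\min(1,\Lambda/N)\big)^{\frac3{13}}\\
&=\Lambda^{3/4}N^{-\gamma}\cdot N^{\frac{19}{78}}\min(1,\Lambda/N)^{\frac{18}{78}}.
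\end{align*}
The last product is increasing in $N$. At $N=\Lambda^{5/4}$ it equals $\Lambda^{77/312}\leq\Lambda^{1/4}$. Hence $\mathrm I_N\lessapprox\Lambda N^{-\gamma}$ in this case as well.
\end{proof}

\section{Almost-sure global well-posedness and scattering}\label{sec:final}

\subsection{Bootstrap argument}
We keep the notation of Section~\ref{sec:conservation}.

\begin{proposition}\label{prop:bootstrap}
Let $\omega$ be as in Proposition~\ref{prop:random}, and let $u^K$ be the solution with data $P_{\leq K}f^\omega$. Then
\[
\sup_{K}\Big(\norm{u^K}_{L^5(\R\times\R^3)}+\norm{u^K-\e^{it\Delta}P_{\leq K}f^\omega}_{Y^1(\R)}\Big)<\infty,
\]
where $K$ ranges over the sufficiently large dyadic integers.
\end{proposition}

\begin{proof}
With the decomposition \eqref{eq:split}, and with all norms taken on $[0,T]$, set
\[
\mathcal B(T)=\Lambda^{-1/2}\norm{\nabla v}_{L^\infty L^2}+\int_0^T\norm{h(t)}_*dt+\Lambda^{-1}\norm{\nabla h'}_{L^1L^2}+\norm{\nabla h''}_{Y'} .
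\]
This function is continuous, because $u^K$ is smooth, and $\mathcal B(0)\lesssim\Lambda^{-3\gamma/4}$. If $\mathcal B(T)\leq1$, then \eqref{eq:A1} and \eqref{eq:A2} hold on $[0,T]$. Propositions~\ref{prop:forcing} and~\ref{prop:energy} then give $\mathcal B(T)\leq C\Lambda^{-\gamma/4}$, with $C$ independent of $\Lambda$, $K$ and $T$. We fix $N_0$, depending on $\omega$, so large that this bound and $\mathcal B(0)$ are at most $1/2$. By continuity, $\mathcal B(T)\leq1/2$ for all $T>0$ and all $K>N_0$.

By \eqref{eq:G1}, $v$ is then bounded in $L^5_{t,x}\cap Y^1$ on $[0,\infty)$, uniformly in $K$. Moreover $\norm{F}_5\lesssim1$, and
\[
u^K-\e^{it\Delta}P_{\leq K}f^\omega=v-\e^{it\Delta}P_{\leq N_0}f^\omega .
\]
This proves the claim for positive times. Negative times follow by considering $\overline{u^K}(-t)$, since the conclusions of Proposition~\ref{prop:random} are invariant under this symmetry.
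\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Given $K$ and $K'$, Proposition~\ref{prop:bootstrap} allows us to divide $\R$ into a bounded number of intervals on which $u^K$ and $u^{K'}$ are small in $L^5_{t,x}$. On each interval we apply the Strichartz estimates to the difference, using
\[
\norm{|u^K|^2u^K-|u^{K'}|^2u^{K'}}_{10/7}\lesssim\big(\norm{u^K}_5^2+\norm{u^{K'}}_5^2\big)\norm{u^K-u^{K'}}_{10/3}.
\]
We obtain
\[
\norm{u^K-u^{K'}}_{L^\infty L^2}+\norm{u^K-u^{K'}}_{10/3}\lesssim\norm{(P_{\leq K}-P_{\leq K'})f^\omega}_{L^2}.
\]
Thus $u^K$ converges in $L^\infty L^2\cap L^{10/3}_{t,x}$ to a function $u\in C(\R;L^2)$, and $u\in L^5_{t,x}$ by Fatou's lemma. The nonlinearities converge in $L^{10/7}_{t,x}$, so $u$ solves \eqref{eq:nls} with data $f^\omega$.

By Proposition~\ref{prop:bootstrap} and weak lower semicontinuity of the $H^1$ norm, the map
\[
t\mapsto\e^{-it\Delta}u(t)-f^\omega
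\]
is bounded and has finite $2$-variation in $H^1$. It therefore has one-sided limits in $H^1$ at every point of $[-\infty,+\infty]$. The limits at $\pm\infty$ are the scattering states $u_\pm$. The map is continuous in $L^2$, so its one-sided limits at finite times agree with its values. Hence it is continuous in $H^1$.

Finally, $\e^{it\Delta}f^\omega\in L^\infty(L^2\cap L^6)$ by Proposition~\ref{prop:random}(a), so the same is true of $u$. Let $\tilde u$ be another solution in $L^\infty_{\rm loc}(L^2\cap L^6)$. On a bounded interval $I$ starting at a time where $u$ and $\tilde u$ agree, the Strichartz estimates give
\[
\norm{u-\tilde u}_{L^4L^3}\lesssim|I|^{1/2}\big(\norm{u}_{L^\infty L^6}^2+\norm{\tilde u}_{L^\infty L^6}^2\big)\norm{u-\tilde u}_{L^4L^3}.
\]
Taking $I$ short and iterating, we conclude that $\tilde u=u$. \qed

\subsection{Proof of Theorem~\ref{thm:sharp}}
Choose $\max(s,0)<\beta<1/3$, and a Schwartz function $\phi\neq0$ with $\widehat\phi$ supported in $[-\frac12,\frac12]^3$. Let $N_j=2^{j!}$ and
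\[
f=\sum_{j\geq3}N_j^{-\beta}\e^{iN_jx_1}\phi\ \in H^s\cap L^2 .
\]
Then $\e^{it\Delta}f^\omega=\sum_jN_j^{-\beta}z_j$, where
\[
z_j=\e^{it\Delta}(\e^{iN_jx_1}\phi_j),\qquad\phi_j=\sum_{l\in\{-1,0,1\}^3}g_{(N_j,0,0)+l}\,Q_l\phi .
\]
The coefficients of the different $\phi_j$ are independent. By the Borel--Cantelli lemmas, almost surely these coefficients are $O(j)$, and along some subsequence all $27$ of them tend to $1$. Along this subsequence $\phi_j\to\phi$ in the Schwartz class. We fix such an $\omega$.

Suppose that $u$ is a solution on $[0,T]$ with $v=u-\e^{it\Delta}f^\omega\in L^\infty H^1$. Then $u\in L^\infty(L^2\cap L^6)$. Take $j$ large in the subsequence, and write $N=N_j$ and $z=z_j$. Decompose
\[
u=N^{-\beta}z+y+r,\qquad y=v+\sum_{i<j}N_i^{-\beta}z_i,\qquad r=\sum_{i>j}N_i^{-\beta}z_i .
\]
By lacunarity, $\norm{y}_{L^\infty H^1}\leq N^{o(1)}$ and $\norm{r}_{L^\infty(L^2\cap L^\infty)}\lesssim N^{-1}$. By Galilean invariance, $|z|\lesssim\jap{x_1-2Nt}^{-1}$ on $[0,T]\times\R^3$, $\norm{z}_{L^\infty(L^2\cap L^6)}\lesssim1$, and $\norm{z}_4\sim1$. Here the constants may depend on $T$ but not on $j$.

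Since $i\partial_ty+\Delta y=|u|^2u$, the local mass identity gives
\[
\frac d{dt}\int\arctan(x_1-2Nt)|y|^2dx=-2N\int\jap{x_1-2Nt}^{-2}|y|^2dx+O(N^{o(1)}).
\]
Hence $\norm{zy}_2^2\leq N^{-1+o(1)}$. Moreover, $z$ has frequencies $\sim N$, so
\[
\Big|\iint|y|^2y\,\overline z\,dxdt\Big|\lesssim N^{-1}\norm{\nabla(|y|^2y)}_{L^\infty L^{6/5}}\leq N^{-1+o(1)}.
\]
Expanding the nonlinearity, we find
\begin{align*}
\int_0^T\!\!\int|u|^2u\,\overline z\,dxdt&=N^{-3\beta}\norm{z}_4^4+O\big(N^{-2\beta}\norm{z}_4^2\norm{zy}_2+N^{-\beta}\norm{zy}_2^2+N^{-1+o(1)}\big)\\
&=N^{-3\beta}\big(\norm{z}_4^4+o(1)\big),
\end{align*}
where we used $\beta<1/3$. On the other hand, by Duhamel's formula, the left-hand side equals $i\int v(T)\overline{z(T)}\,dx$. This is $O(N^{-1})$, because $v(T)\in H^1$. Since $3\beta<1$, we reach a contradiction as $j\to\infty$. \qed

\end{document}
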